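\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\gf}{\mathsf g}
\newcommand{\rot}{\mathsf r}

\title{The dimension of the pluriharmonic measure on the Bers boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Miyachi identified Demailly's pluriharmonic measure on the Bers boundary with the Thurston measure. We estimate its Hausdorff dimension. For closed surfaces of genus $g\ge2$ the dimension is at most $6g-6-2\Lambda/(3g-3+\Lambda)$, where $\Lambda$ is the sum of the anti-invariant Kontsevich--Zorich exponents of the principal stratum. In particular, the codimension exceeds $22/65$ in every genus. The constant comes from an exact formula for the mean decay of the Jacobian of the Bers embedding.
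\end{abstract}

\maketitle

\section{Introduction}

\subsection{Makarov's theorem and a dictionary}
By Makarov's theorem \cite{Mak}, the harmonic measure of a bounded simply connected plane domain has dimension one, however wild the boundary is. The Bers slice is a bounded domain in several variables, and Miyachi \cite{Mi} determined its pluriharmonic measure. We ask how large this measure is in the Euclidean metric. Table~\ref{tab} lists what replaces each ingredient of Makarov's upper bound.

\begin{table}[h]
\begin{tabular}{|c|c|}\hline
Riemann map $f$ & Bers embedding $\beta$, in dimension $\xi$\\ \hline\hline
Harmonic measure & Thurston measure\\ \hline
$\log|f'|$ is harmonic & $\log|\det d\beta|$ is pluriharmonic\\ \hline
Mean decay rate $2$ & Mean decay rate $\xi+\Lambda$\\ \hline
Volume entropy $2$ & Volume entropy $2\xi$\\ \hline
Koebe distortion theorem & Ending laminations and Yomdin's lemma\\ \hline
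\end{tabular}
\caption{A dictionary}\label{tab}
\end{table}

\subsection{Results}
Let $\T$ be the Teichm\"uller space of a closed surface of genus $g\ge2$, and put $\xi=3g-3$. Fix $x_0\in\T$. Let $\beta\colon\T\to B\subset\C^\xi$ be the Bers embedding based at $x_0$, and let $\mu$ be the pluriharmonic measure \cite{De} on $\partial B$ with pole at any point of $B$. By \cite{Mi}, $\mu$ is the image of the Thurston measure under the ending lamination map. The \emph{dimension} of $\mu$ is the least Hausdorff dimension of a Borel set of full measure.

Let $1=\lambda_1^-\ge\dots\ge\lambda_\xi^-$ be the non-negative Lyapunov exponents of the anti-invariant Hodge bundle over the principal stratum of quadratic differentials, and let $\Lambda$ be their sum. By \cite[Theorem 2]{EKZ},
\begin{equation}\label{ekz}
\Lambda=\frac{11}{18}(g-1)+\frac{\pi^2}{3}c_{\rm area},
\end{equation}
where $c_{\rm area}>0$ is the area Siegel--Veech constant of the stratum.

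\begin{theorem}[Dimension bound]\label{main}
For every $g\ge2$ and every base point $x_0$,
\[
\dim\mu\ \le\ 2\xi-\frac{2\Lambda}{\xi+\Lambda}\ <\ 6g-6-\frac{22}{65}.
\]
\end{theorem}

The second inequality follows from \eqref{ekz}. In genus two, $\Lambda=5/3$ and the bound is $37/7$. For $\xi=\Lambda=1$, the values for once-punctured tori, the formula gives Makarov's value $1$.

The exponent $\xi+\Lambda$ is an invariant of the complex manifold $\T$. A unit area differential $q$ with simple zeros defines a Hermitian norm on the tangent space at its base point (\S\ref{sec:jac}). Write $\Jac_q$ for the modulus of the Jacobian in this norm, and $\gf_t$ for the Teichm\"uller flow. We call a Borel set $U$ of unit area differentials a \emph{window} if it is rotation invariant, has positive Masur--Veech measure $\tilde\nu(U)$, and is relatively compact in the principal stratum over $\T$.

\begin{theorem}[Jacobian formula]\label{jac}
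Let $f\colon\T\to\C^\xi$ be holomorphic and locally injective. For every window $U$,
\[
\lim_{t\to\infty}\frac1{t\,\tilde\nu(U)}\int_U\log\Jac_{\gf_tq}f\;d\tilde\nu(q)=-(\xi+\Lambda).
\]
\end{theorem}

For $g\ge2$ the bound in Theorem~\ref{main} is larger than $2\xi-1$. So we do not obtain the full analogue $\dim\mu\le2\xi-1$ of Makarov's inequality, and we do not claim that our bound is sharp.

\subsection{History and motivation}
One aim stated in \cite{Mi} is to relate Thurston theory to the Euclidean geometry of the Bers boundary. The sequel \cite{Mi2} treats bounded pluriharmonic functions by disintegrating the Thurston measure along Teichm\"uller disks, and we borrow that point of view. We know of no published estimate for $\dim\mu$ when $\xi\ge2$.

The closest earlier work is that of Binder and DeMarco \cite{BD}. They bound the dimension of the equilibrium measure of a polynomial endomorphism of $\C^n$ by combining its entropy with its Lyapunov exponents. Coverings of this kind go back to Ledrappier \cite{Le}, among others. Deroin and Dujardin \cite{DD} obtained Makarov type results for projective structures, concerning harmonic measures on the Riemann sphere. The curvature formula behind Theorem~\ref{jac} is due to Kontsevich and Forni \cite{Fo,EKZ}. The use of reparametrizations to control volume along an orbit is Yomdin's \cite{Y2}.

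In our setting no single map acts on the domain and extends across its boundary, and there is no Koebe theorem. We replace the map by changes of trace coordinates, which are polynomial and hence defined beyond $\partial B$. The Poisson formula controls their size on average. The ending lamination theorem shows that they add no entropy.

\subsection{About this paper}
In \S\ref{sec:one} we explain the count in dimension one. In \S\ref{sec:back} we collect the results that we quote. Theorem~\ref{jac} is proved in \S\ref{sec:jac}. Trace coordinates are estimated in \S\ref{sec:charts} and followed along a random walk in \S\ref{sec:walk}. Theorem~\ref{main} is proved in \S\ref{sec:cover}. The letter $C$ denotes constants that depend only on $g$ and $x_0$, unless other dependence is indicated.

\section{The one dimensional case}\label{sec:one}
This section is only a guide and is not used in the proofs. We give the unit disk the metric of curvature $-4$. For a Riemann map $f$, the function $\log|f'|$ is harmonic. Hence the geometric mean of $(1-|z|^2)|f'(z)|$ over the circle of radius $t$ is comparable to $e^{-2t}$. This circle consists of about $e^{2t}$ unit arcs. By distortion estimates, most boundary points behind a typical arc lie in a disk of radius about $e^{-2t}$. This gives dimension at most $2/2=1$.

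In Teichm\"uller space the sphere of radius $t$ consists of about $e^{2\xi t}$ unit cells. Suppose that the boundary behind each cell lay in a complex ellipsoid with bounded axes whose product is $\varrho=e^{-(\xi+\Lambda)t}$. Each ellipsoid is covered by about $\varrho^{-(2\xi-2)}$ balls of radius $\varrho$. We would get the dimension $2\xi-2+2\xi/(\xi+\Lambda)$, which is the bound of Theorem~\ref{main}. The work lies in finding a substitute for the ellipsoids.

\section{Background}\label{sec:back}

\subsection{Teichm\"uller theory}
Let $\pi$ be the fundamental group of the surface, $\Mod$ the mapping class group, and $d_T$ the Teichm\"uller distance. For a closed curve or a measured foliation $w$, its hyperbolic and extremal lengths satisfy
\begin{equation}\label{len}
\ell_y(w)\le e^{2d_T(x,y)}\ell_x(w),\qquad
\ell_y(w)\le C\Ext_y(w)^{1/2}\le Ce^{d_T(x,y)}\Ext_x(w)^{1/2}.
\end{equation}
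By \cite{ABEM},
\begin{equation}\label{count}
\#\{h\in\Mod: d_T(x_0,hx_0)\le L\}\le Ce^{2\xi L}.
\end{equation}

The group $\mathrm{SL}_2(\mathbb R)$ acts on the unit area differentials over $\T$ and preserves $\tilde\nu$. We write $\rot_\theta$ for the rotations. The quotient of $\tilde\nu$ by $\Mod$ is a probability measure $\nu$, and $\gf_t$ is mixing for it. The vertical foliation maps $\tilde\nu$ to the Thurston measure class, and almost every foliation is minimal and filling \cite{Mas,Ve}.

Let $\operatorname{sys}(x)$ be the hyperbolic systole, and put
\[
R(x)=\max\{1,\log(1/\operatorname{sys}(x))\}.
\]
Then $\operatorname{diam}(x)\le CR(x)$. All moments of $R$ are finite for $\nu$. Indeed, a systole below $\epsilon$ forces a saddle connection shorter than $C\sqrt\epsilon$, and this has probability $O(\epsilon)$ by \cite{MS}.

We identify a Teichm\"uller disk with the unit disk. A point $\zeta$ of its circle determines the projective foliation $F_\zeta$ contracted by the rays ending at $\zeta$. Distinct points give \emph{transverse} foliations: no nonzero foliation has zero intersection with both. The function $z\mapsto\Ext_z(F_\zeta)$ is a constant multiple of $|\zeta-z|^2/(1-|z|^2)$. We write $\omega_z$ for the harmonic measure of the disk at $z$.

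\subsection{Kleinian surface groups}
Let $\mathcal X$ be the $\mathrm{SL}_2(\C)$ character variety of $\pi$, and let $AH\subset\mathcal X$ be the closed set of discrete faithful characters. The length $\ell_\rho(F)$ is continuous on $AH\times\mathcal{MF}$ \cite{Br}. Monodromy, with a choice of lift, gives a holomorphic map $\varphi\mapsto\rho_\varphi$ from $\C^\xi$ to $\mathcal X$ that sends $\overline B$ into $AH$. We write $\ell_\varphi$ for $\ell_{\rho_\varphi}$, and we regard functions on $\mathcal X$ as functions of $\varphi$. We use four facts.

\begin{enumerate}
\item[(K1)] \emph{Bers' inequality} \cite{Be}. We have $\ell_{\beta(y)}\le2\min\{\ell_y,\ell_{x_0}\}$. Hence $\ell_\varphi\le2\ell_{x_0}$ for $\varphi\in\overline B$.
\item[(K2)] If $F$ is minimal and filling, then every Teichm\"uller ray contracting $F$ converges to one point $\Xi(F)\in\partial B$, and $\ell_{\Xi(F)}(F)=0$. The measure $\mu$ is the image of the Thurston measure under $\Xi$ \cite{Mi}.
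\item[(K3)] \emph{The double limit theorem} \cite{Th,Ot}. Suppose that $F_i\to F$ and $G_i\to G$ with $F,G$ transverse. If $\rho_i\in AH$ and $\ell_{\rho_i}(F_i)+\ell_{\rho_i}(G_i)$ is bounded, then $(\rho_i)$ has a convergent subsequence.
\item[(K4)] If $F,G$ are transverse, minimal and filling, then at most $N_0=2^{2g+1}$ points of $AH$ satisfy $\ell_\rho(F)=\ell_\rho(G)=0$.
\end{enumerate}
Fact (K4) is the ending lamination theorem \cite{BCM}. The two laminations are not realized, so they are the ending laminations of the two ends, in one of two orders. Each resulting group has $2^{2g}$ lifts to $\mathrm{SL}_2(\C)$.

On a Teichm\"uller disk, $\beta$ is bounded and holomorphic. Its radial limit is $\beta^*(\zeta)=\Xi(F_\zeta)$ for almost every $\zeta$. Hence
\begin{equation}\label{jensen}
u(\beta(z))\le\int u(\beta^*(\zeta))\,d\omega_z(\zeta)
\end{equation}
for every plurisubharmonic function $u$ on $\C^\xi$. For $w\in\pi$, the function $\varphi\mapsto\ell_\varphi(w)$ is continuous on $\overline B$ and pluriharmonic on $B$. The Poisson formula and (K1) give
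\begin{equation}\label{mean}
\int\ell_{\beta^*(\zeta)}(w)\,d\omega_z(\zeta)=\ell_{\beta(z)}(w)\le2\ell_z(w).
\end{equation}

\subsection{Two lemmas of Yomdin}
Call a $C^r$ map on $[0,1]^l$ \emph{tame} if its derivatives of orders $1,\dots,r$ have norm at most $1$. Below, $C_r$ depends only on $r$ and the dimensions.

\begin{lemma}[{\cite{Y2,Gr}}]\label{Y1}
Let $u\colon[0,1]^l\to\mathbb R^m$ be $C^r$ with $\|D^ru\|\le K$, where $K\ge1$. The preimage of the closed unit ball is covered by the images of at most $C_rK^{l/r}$ tame maps $\psi\colon[0,1]^l\to[0,1]^l$ such that $u\circ\psi$ is tame.
\end{lemma}

\begin{lemma}[{Quantitative Sard theorem \cite{Y1}}]\label{Y2}
Let $r\ge2$, let $\sigma\colon[0,1]^l\to\mathbb R^l$ be tame, and let $1\ge t_1\ge\dots\ge t_l\ge\varrho>0$. Consider the points at which the $i$-th singular value of $D\sigma$ is at most $t_i$ for every $i$. Their image is covered by at most $C_r\,t_1\cdots t_l\,\varrho^{-l-l/r}$ balls of radius $\varrho$.
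\end{lemma}

\section{The Jacobian formula}\label{sec:jac}
Let $q$ be a differential with simple zeros on $x\in\T$. Following Dumas \cite{Du}, we give the cotangent space at $x$ the Hermitian norm
\[
\|\eta\|_q^2=\|q\|\int\frac{|\eta|^2}{|q|}.
\]
By the Cauchy--Schwarz inequality, $\int|\eta|\le\|\eta\|_q$. So the dual norm is at most the Teichm\"uller norm:
\begin{equation}\label{dual}
\|v\|_q\le\|v\|_T\qquad(v\in T_x\T).
\end{equation}
Let $f$ be as in Theorem~\ref{jac}. Put $D(q)=-\log\Jac_qf=-\log\|df_1\wedge\dots\wedge df_\xi\|_q$.

\begin{proposition}\label{lap}
There is a bounded function $\kappa$, invariant under $\Mod$ and rotations, with $\int\kappa\,d\nu=\xi+\Lambda$, such that
\begin{equation}\label{green}
\int_0^{2\pi}D(\gf_t\rot_\theta q)\frac{d\theta}{2\pi}-D(q)
=\int_0^t m_t(s)\int_0^{2\pi}\kappa(\gf_s\rot_\theta q)\frac{d\theta}{2\pi}\,ds .
\end{equation}
Here $m_t(s)=\sinh(2s)\log(\tanh t/\tanh s)\in[0,1]$, and $\int_0^tm_t=\log\cosh t$.
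\end{proposition}

\begin{proof}
Let $w$ be a flat coordinate for $q$. On the Teichm\"uller disk of $q$, the differentials $q_z=(dw+z\,d\bar w)^2$ form a holomorphic family with $\|q_z\|=1-|z|^2$. Let $\hat\omega_z$ be the square root of $q_z$ on the orienting double cover.

Pulling back $\eta$ and dividing by $\hat\omega_z$ gives a holomorphic isomorphism from $T^*\T$, restricted to the disk, onto the anti-invariant Hodge bundle $H^{1,0}_-$. The squared Hodge norm of the image of $\eta$ is $2\int|\eta|^2/|q_z|$. The forms $df_j$ therefore give a holomorphic frame $\alpha_1,\dots,\alpha_\xi$ of $H^{1,0}_-$, and
\[
D=-\frac\xi2\log(1-|z|^2)-\frac12\log\det\bigl(\langle\alpha_i,\alpha_j\rangle\bigr)+\text{const}.
\]

Let $\Delta$ be the Laplacian of curvature $-4$, so that $\Delta\log(1-|z|^2)=-4$. The function $-\frac14\Delta\log\det(\langle\alpha_i,\alpha_j\rangle)$ does not depend on the holomorphic frame. By the Kontsevich--Forni formula it is bounded and has mean $\Lambda$ \cite{Fo,EKZ,FMZ}. Let $\kappa$ be $\xi$ plus this function. Then $\Delta D=2\kappa$.

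The circle averages $\overline D$ and $\overline\kappa$ thus satisfy $(\sinh(2s)\overline D{}')'=2\sinh(2s)\overline\kappa$. Integrating twice gives \eqref{green}. The value of $\int m_t$ follows from $\Delta\log\cosh s=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{jac}]
Average \eqref{green} over $U$. The function $D$ is bounded on $U$. By mixing, the average of $\kappa\circ\gf_s$ over $U$ tends to $\xi+\Lambda$ as $s\to\infty$. Since $0\le m_t\le1$ and $\int_0^tm_t\sim t$, the theorem follows.
\end{proof}

From now on, $D$ is the function associated with $\beta$.

\section{Trace charts}\label{sec:charts}
We attach trace coordinates to each $x\in\T$, with bounds in terms of $R=R(x)$. We let $\pi$ act on $\mathbb H$ as the Fuchsian group of $x$.

\begin{lemma}\label{gens}
There is a constant $C_0$ with the following property. For every $x$ there are a point $p\in\mathbb H$ and a symmetric set $S\subset\pi$ containing $1$ such that
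\begin{enumerate}
\item[(a)] $\#S\le C_0R^2$, and $d(p,sp)\le C_0R$ for $s\in S$;
\item[(b)] every $\gamma\in\pi$ is a product of at most $C_0R(1+d(p,\gamma p))$ elements of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the thick--thin decomposition, $x$ is covered by at most $CR$ unit balls. Lift their centers to points $p_a$ within distance $\operatorname{diam}(x)$ of $p=p_1$. Put $T_{ab}=\{\gamma:d(p_a,\gamma p_b)\le3\}$. Cutting the segment $[p,\gamma p]$ into unit pieces writes $\gamma$ as a product of at most $d(p,\gamma p)+1$ elements of the sets $T_{ab}$.

Let $\epsilon_0$ be a Margulis constant. Choose a maximal subset $T'_{ab}\subset T_{ab}$ for which the points $\gamma p_b$ are $\epsilon_0$-separated. It has bounded size. Each element of $T_{ab}$ is an element of $T'_{ab}$ times an element that moves $p_b$ less than $\epsilon_0$.

The latter elements are powers $\gamma_b^j$ of a single element, with $|j|\le\epsilon_0/\operatorname{sys}(x)$. Writing $j$ in binary expresses $\gamma_b^j$ through at most $CR$ elements $\gamma_b^{\pm2^i}$, each of which moves $p_b$ less than $\epsilon_0$. Let $S$ consist of these elements, the sets $T'_{ab}$, their inverses, and $1$.
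\end{proof}

For any such $S$, let $W=S\cdot S\cdot S$. We call
\[
f\colon\mathcal X\to\C^W,\qquad f(\rho)=(\tr\rho(w))_{w\in W},
\]
a \emph{chart at $x$}. We have $\#W\le CR^6$, and $\ell_x(w)\le CR$ for $w\in W$. A mapping class $h$ carries a chart at $x$ to a chart at $hx$. Since $\pi$ is countable, a chart can be chosen as a Borel function of $x$.

\begin{lemma}[Change of chart]\label{change}
Let $f,f'$ be charts at $x,x'$ with $d_T(x,x')\le L$. There is a polynomial map $P$ with $f'=P\circ f$ such that, for every $a\in\C^W$, the norm and the Lipschitz constant of $P$ on the unit ball around $a$ are at most
\[
\exp\bigl(C_LR(x)^2\log(2+|a|)\bigr).
\]
\end{lemma}

\begin{proof}
The Vogt identity \cite{Go} writes $\tr(A_1A_2A_3Y)$ as a fixed linear combination of terms of the following kind. Each term is $\tr(VY)$, where $V$ is a product of at most two of the $A_i$, multiplied by at most three traces of products of at most three of the $A_i$. By induction, the trace of a word of length $n$ in $S$ is a polynomial in $f$ of degree at most $3n$. The moduli of its coefficients have sum at most $C^n$.

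By \eqref{len}, each curve of $f'$ has length at most $C_LR$ on $x$. It is therefore conjugate to an element moving $p$ at most $C_LR$. By Lemma~\ref{gens}, this element is a word of length at most $C_LR^2$ in $S$. Since $f'$ has at most $C_LR^6$ coordinates, the bounds follow.
\end{proof}

The proof also shows that every trace is a polynomial in $f$. Hence $f$ is a proper map. The next lemma says that a chart at $y$ detects every motion of $y$, however far $y$ is from $x_0$.

\begin{lemma}[Nondegeneracy]\label{nondeg}
If $f$ is a chart at $y$ and $v\in T_y\T$, then
\[
|d(f\circ\beta)(v)|\ge e^{-CR(y)^3}\|v\|_T .
\]
\end{lemma}

\begin{proof}
Put $\rho=\rho_{\beta(y)}$ and $R=R(y)$. A dot denotes the derivative along $v$. We assume $|\dot f|\le1$ and show that $\|v\|_T\le e^{CR^3}$.

\emph{Normalization.} Let $\Omega$ be the component of the domain of discontinuity that covers $y$. Let $u\colon\mathbb H\to\Omega$ be the equivariant conformal map. Take $p=i$, and conjugate $\rho$ so that the osculating M\"obius map of $u$ at $p$ is the identity.

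By Nehari's bound on the Schwarzian and Gronwall's inequality, for $k\in\mathrm{PSL}_2(\mathbb R)$ the osculating map of $u\circ k$ at $p$ has norm at most $e^{C(1+d(p,kp))}$. This has two consequences. First, $\|\rho(s)\|\le e^{CR}$ for $s\in S$. Second, if $H\in\mathfrak{sl}_2(\C)$ is viewed as a vector field, then $u^*H$ has hyperbolic norm at most $e^{C(1+d(p,z))}\|H\|$ at $z$.

\emph{From traces to matrices.} Let $A_1,A_2$ be the images of two non-commuting elements of $S$, and put $t=\tr[A_1,A_2]-2$. J\o rgensen's inequality \cite{Jo} for the pair $([A_1,A_2],A_1)$ reads
\[
|t(t+4)|+|t(t+4-\tr^2A_1)|\ge1 .
\]
Hence $|t|\ge e^{-CR}$. The matrices $(E_1,\dots,E_4)=(I,A_1,A_2,A_1A_2)$ have Gram determinant $\det(\tr E_iE_j)=-t^2$. So they form a basis of $M_2(\C)$, and the coordinate functionals have norm at most $e^{CR}$.

The coordinates of $E_iE_j$ and of $\rho(s)$, $s\in S$, in this basis are rational functions of $f$ with denominator $t^2$ and of bounded degree. Their derivatives are therefore at most $e^{CR}$. Define a linear map $\delta$ by $\delta(E_i)=\dot E_i$. Differentiating the expansions of $E_iE_j$ and $\rho(s)$ gives
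\[
\|\delta(XY)-\delta(X)Y-X\delta(Y)\|\le e^{CR}\|X\|\|Y\|,\qquad
\|\dot\rho(s)-\delta(\rho(s))\|\le e^{CR}.
\]
Let $e_{ij}$ be the matrix units, and put $H=\sum_j\delta(e_{j1})e_{1j}$. Use the first estimate with $Y=e_{j1}$, together with the identity $\sum_jXe_{j1}\otimes e_{1j}=\sum_je_{j1}\otimes e_{1j}X$. We get $\|\delta(X)-[H,X]\|\le e^{CR}\|X\|$.

So, after subtracting a coboundary, the cocycle $c(\gamma)=\dot\rho(\gamma)\rho(\gamma)^{-1}$ satisfies $\|c(s)\|\le e^{CR}$ for $s\in S$. By Lemma~\ref{gens}(b), $\|c(\gamma)\|\le e^{CR^3}$ whenever $d(p,\gamma p)\le2\operatorname{diam}(y)+1$.

\emph{From matrices to a Beltrami differential.} Choose a smooth function $\chi\ge0$ supported in the ball of radius $\operatorname{diam}(y)+1$ around $p$, with $\sum_\gamma\chi\circ\gamma^{-1}=1$ and $|\nabla\chi|\le e^{CR}$. The vector field
\[
V=\sum_{\gamma\in\pi}(\chi\circ\gamma^{-1})\,u^*c(\gamma)
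\]
satisfies $V-\gamma_*V=u^*c(\gamma)$. The infinitesimal quasiconformal deformation that induces $\dot\rho$ satisfies the same relation, after a holomorphic vector field is subtracted. The difference of the two descends to $y$. Hence $\bar\partial V$ represents $v$.

On the ball of radius $\operatorname{diam}(y)$ around $p$, the sum has at most $e^{CR}$ nonzero terms. The estimates above give $\|\bar\partial V\|_\infty\le e^{CR^3}$.
\end{proof}

\section{Random walks on Teichm\"uller disks}\label{sec:walk}

\subsection{The walk}
Fix a window $U$, and choose $q_0\in U$ according to normalized $\tilde\nu$. Define $q_k$ for $k\in\mathbb Z$ by running the chain $q\mapsto\rot_\theta\gf_1\rot_{\theta'}q$ forward and backward from $q_0$, with independent uniform angles. The base points $z_k$ of $q_k$ lie in one Teichm\"uller disk. Each step moves to a uniform point of the circle of radius $1$.

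The transition operator $T$ is self-adjoint on $L^2(\nu)$. If $T^2u=u$, then $u$ is invariant under the rotation group and under its conjugate by $\gf_1$. So $u$ is invariant under $\mathrm{SL}_2(\mathbb R)$ and is constant. The stationary chain on moduli space is therefore mixing. Our chain projects to a law with bounded density with respect to the stationary one. This gives the following fact.

\begin{enumerate}
\item[(M)] Let $H$ be a $\Mod$-invariant function of the path that is integrable for the stationary chain. As $k\to\infty$, $\E\,H((q_{k+j})_j)$ tends to the stationary mean of $H$, which does not depend on $U$.
\end{enumerate}

Put $\tau=\log\cosh1$. Since $\Delta\log\cosh d_T(z_0,\cdot)=2$ on the disk, we have $\E\log\cosh d_T(z_0,z_N)=N\tau$. Hence
\begin{equation}\label{drift}
\E\,d_T(z_0,z_N)\le N\tau+\log2 .
\end{equation}

In the disk coordinate, $(z_k)_{k\ge0}$ is a bounded martingale. It converges to a boundary point $\zeta^+$, whose law given $(q_j)_{j\le k}$ is $\omega_{z_k}$ for $k\ge0$. In the same way $z_k\to\zeta^-$ as $k\to-\infty$. Let $F^\pm$ represent $F_{\zeta^\pm}$. Almost surely they are transverse, minimal and filling. The formula for extremal length on the disk gives
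\begin{equation}\label{ratios}
\frac{\Ext_{x_0}(F^-)}{\Ext_{z_k}(F^-)}\to0\quad(k\to\infty),\qquad
\frac{\Ext_{z_n}(F^+)}{\Ext_{z_k}(F^+)}\to0\quad(n-k\to\infty)
\end{equation}
in probability.

We call $\varphi=\Xi(F^+)$ the \emph{endpoint} of the path. Its law is absolutely continuous with respect to $\mu$. Let $f_k$ be a chart at $z_k$, with curve set $W_k$. With $C_1$ the constant of Lemma~\ref{change} for $L=1$, put
\[
A_k=C_1R(z_k)^2\log(2+|f_k(\varphi)|),\qquad
J_k=\bigl|{\textstyle\bigwedge^\xi}(df_k)_\varphi\bigr| .
\]
The change from $f_k$ to $f_{k+1}$ is $e^{A_k}$-Lipschitz on the unit ball around $f_k(\varphi)$. In particular,
\begin{equation}\label{upper}
\log J_n\le C_U+\xi\sum_{k<n}A_k .
\end{equation}

\subsection{Uniform integrability}

\begin{lemma}\label{ui}
For every $\eta>0$ there is $M$, independent of $U$, such that $\limsup_k\E(A_k-M)_+\le\eta$.
\end{lemma}

\begin{proof}
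Write $R=R(z_k)$. Since $|\tr\rho(w)|\le2e^{\ell_\rho(w)/2}$, we have $A_k\le CR^2\bigl(R+\sum_{w\in W_k}\ell_\varphi(w)\bigr)$. By \eqref{mean},
\begin{equation}\label{cond}
\E\bigl(A_k\mid(q_j)_{j\le k}\bigr)\le CR^9 .
\end{equation}

Fix $R_*$ and a small $\alpha>0$. Let $\mathcal P$ be the event that $R\le R_*$ and $2\ell_{x_0}(F^-)\le\Ext_{z_k}(F^-)^{1/2}$. It is determined by $(q_j)_{j\le k}$. By \eqref{cond}, \eqref{ratios} and (M),
\[
\limsup_k\E(A_k1_{\mathcal P^c})\le C\int_{R>R_*}R^9\,d\nu .
\]

Now condition on a past in $\mathcal P$, and center the disk at $z_k$. Let $I$ be the arc of length $\alpha$ centered at $\zeta^-$, and let $z'=(1-\alpha)\zeta^-$. On $I$ we have $\omega_{z_k}\le C\alpha\,\omega_{z'}$. Also $e^{d_T(z_k,z')}\le(2/\alpha)^{1/2}$. The curves in $W_k$ have bounded length on a thick surface, so their extremal lengths on $z_k$ are bounded in terms of $R_*$. By \eqref{mean} and \eqref{len},
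\[
\int_I\ell_{\beta^*(\zeta)}(w)\,d\omega_{z_k}\le C\alpha\,\ell_{z'}(w)\le C(R_*)\,\alpha^{1/2}\qquad(w\in W_k).
\]
So the event $\mathcal P\cap\{\zeta^+\in I\}$ contributes at most $C(R_*)\alpha^{1/2}$ to $\E A_k$.

Finally, suppose that $\mathcal P$ holds and $\zeta^+\notin I$. Scale $F^\pm$ to have extremal length $1$ on $z_k$. Modulo $\Mod$, the triple $(z_k,F^-,F^+)$ lies in a compact set on which the two foliations are transverse. By (K1) and (K2), $\ell_\varphi(F^-)\le1$ and $\ell_\varphi(F^+)=0$. By (K3), $A_k$ is at most a constant $M(R_*,\alpha)$. We choose $R_*$ large and then $\alpha$ small.
\end{proof}

\subsection{Expansion at the boundary}

\begin{lemma}\label{expand}
For every $\varepsilon\in(0,1)$ there is $c>0$, independent of $U$, such that
\[
\liminf_{n\to\infty}\Pb\bigl(\log J_n\ge(\xi+\Lambda-\varepsilon)\tau n\bigr)\ge c .
\]
\end{lemma}

\begin{proof}
The function $\log|\bigwedge^\xi df_n|$ is plurisubharmonic on $\C^\xi$. By Lemma~\ref{nondeg} and \eqref{dual}, its value at $\beta(z_n)$ is at least $D(q_n)-CR(z_n)^3$. So \eqref{jensen} gives
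\[
\E\log J_n\ge\E D(q_n)-C\,\E R(z_n)^3 .
\]
By \eqref{green} with $t=1$ and by (M), $\E D(q_{k+1})-\E D(q_k)\to(\xi+\Lambda)\tau$. Hence
\[
\liminf_n\frac1n\E\log J_n\ge(\xi+\Lambda)\tau .
\]

Take $M_0$ from Lemma~\ref{ui} with $\eta=\varepsilon\tau/(2\xi)$. Let $p_n$ be the probability in the statement. By \eqref{upper},
\[
\frac1n\E\log J_n\le(\xi+\Lambda-\varepsilon)\tau+\xi M_0\,p_n+\frac{\varepsilon\tau}2+o(1).
\]
So $c=\varepsilon\tau/(2\xi M_0)$ works.
\end{proof}

\section{Covering the endpoints}\label{sec:cover}
Put $\mathbf d=2\xi-2+2\xi/(\xi+\Lambda)$. This is the bound in Theorem~\ref{main}.

\begin{proposition}\label{cover}
For every $s>\mathbf d$ there is $c>0$ with the following property. For every window $U$ there is a Borel set $Z\subset\C^\xi$ of Hausdorff dimension at most $s$ with $\Pb(\varphi\in Z)\ge c/2$.
\end{proposition}

Fix a small $\varepsilon>0$, and take $c\le1$ from Lemma~\ref{expand}. All further choices may depend on $U$. In expressions $C\varepsilon$, the constant $C$ still depends only on $g$ and $x_0$.

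\subsection{Bounded and confined times}
Fix a chart at $x_0$, with values in $\C^d$. For each $k$ choose $h_k\in\Mod$ minimizing $d_T(z_k,h_kx_0)$. Let $\Phi_k$ be the chart at $h_kx_0$ obtained by transporting the fixed one. We choose constants in the following order.

\begin{enumerate}
\item[(1)] By Lemma~\ref{ui}, choose an integer $M\ge1$ with $\limsup_k\E(A_k-M)_+\le\varepsilon c/20$.
\item[(2)] Call $k$ \emph{bounded} if $d_T(z_k,h_kx_0)\le R_0$ and $|\Phi_k(\varphi)|\le R_1$. By (M), Lemma~\ref{change} and \eqref{cond}, we can choose $R_0$ and $R_1$ so that $0$ is always bounded and
\[
\limsup_k\Pb(k\text{ is not bounded})\le\varepsilon c/(20M).
\]
\item[(3)] By Lemma~\ref{change}, choose an integer $C_*$ so that, at bounded times, the changes between $\Phi_k$ and $f_k$ are $e^{C_*/2}$-Lipschitz on the unit balls around the images of $\varphi$.
\item[(4)] Choose an integer $r\ge2$ with $2\xi(M+5)/r\le\varepsilon$.
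\item[(5)] Choose an integer $N$ large in terms of all of these, and put $a_*=MN+C_*$.
\end{enumerate}

Charts are proper and lengths are continuous. So there is a constant $R_2$ such that, if $n$ is bounded, then
\begin{equation}\label{top}
\rho\in AH,\ |\Phi_n(\rho)|\le R_1\quad\Longrightarrow\quad
\ell_\rho(G)\le R_2\Ext_{z_n}(G)^{1/2}\ \text{ for all }G\in\mathcal{MF}.
\end{equation}
For $0<k<n$, let $Y_{k,n}$ be the image under $\Phi_k$ of the set
\[
\bigl\{\rho\in AH:\ \ell_\rho(F^+)\le R_2\Ext_{z_n}(F^+)^{1/2},\ \ \ell_\rho(F^-)\le2\ell_{x_0}(F^-)\bigr\}.
\]
Call $k$ \emph{confined} if $Y_{k,n}$ is covered by $N_0$ balls of radius $e^{-a_*}$.

\begin{lemma}\label{conf}
The probability that $k$ is confined tends to $1$ as $k\to\infty$ and $n-k\to\infty$.
\end{lemma}

\begin{proof}
For $\eta>0$, consider the set of $\rho\in AH$ with $\ell_\rho(F^\pm)\le\eta\Ext_{z_k}(F^\pm)^{1/2}$ for both signs. By (K3) and (K4), these sets are compact and decrease to at most $N_0$ points as $\eta\to0$.

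Let $\eta_k$ be the supremum of those $\eta\le1$ for which the image of this set under $\Phi_k$ is covered by $N_0$ balls of radius $e^{-a_*}$, for each of the finitely many choices of $h_k$. Then $\eta_k$ is almost surely positive, and it is a fixed $\Mod$-invariant function of the shifted path. By (M), $\limsup_k\Pb(\eta_k\le\eta)\to0$ as $\eta\to0$. The lemma now follows from \eqref{ratios} and \eqref{len}.
\end{proof}

Let $n$ be a large multiple of $N$. Let $\mathcal E_n$ be the event that all of the following hold:
\begin{enumerate}
\item[(i)] $n$ is bounded and $\log J_n\ge(\xi+\Lambda-\varepsilon)\tau n$;
\item[(ii)] $\sum_{k<n}(A_k-M)_+\le\varepsilon n$;
\item[(iii)] all but $\varepsilon n/(MN)$ of the multiples of $N$ in $(0,n)$ are bounded and confined;
\item[(iv)] $\sum_{j<n/N}d_T(z_{jN},z_{(j+1)N})\le(\tau+\varepsilon)n$.
\end{enumerate}
By Lemma~\ref{expand} and choice (2), condition (i) has probability at least $c-c/20-o(1)$. By Markov's inequality and Lemma~\ref{conf}, each of (ii) and (iii) fails with probability at most $c/20+o(1)$. By \eqref{drift} and the law of large numbers, (iv) fails with probability $o(1)$. So $\Pb(\mathcal E_n)\ge c/2$ for large $n$.

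\subsection{Counting types}
Consider a path in $\mathcal E_n$. Let $0=k_0<k_1<\dots<k_p=n$ consist of $0$, $n$, and the bounded confined multiples of $N$ between them. Then $p\le n/N$. Write $\Phi^i=\Phi_{k_i}$ and $w_i=\Phi^i(\varphi)$. Put $a_p=0$ and
\[
a_i=C_*+\Bigl\lceil\sum_{k_i\le k<k_{i+1}}\max\{A_k,M\}\Bigr\rceil\ \ge a_*\qquad(i<p).
\]
Composing changes of chart gives polynomial maps $P_i\colon\C^d\to\C^d$ with
\begin{equation}\label{block}
\Phi^{i+1}=P_i\circ\Phi^i\ \text{ on }\mathcal X,\qquad
|P_i(w)-w_{i+1}|\le1\ \text{ if }\ |w-w_i|\le e^{-a_i}.
\end{equation}
By (ii) and (iii), and since $N$ is large,
\begin{equation}\label{sums}
\sum_{i<p}(a_i-a_*)\le\varepsilon n+p+M(n-pN)\le3\varepsilon n,\qquad
\sum_{i\le p}a_i\le(M+5)n .
\end{equation}

Put $\delta_i=e^{-a_i}/(2+\sqrt{2\xi})$. Let $Q_i$ be the cube containing $w_i$ in the standard grid of $\C^d$ whose cubes have diameter $\delta_i$. The \emph{type} of the path is the list of the $k_i$, the $h_{k_i}$, the $a_i$ and the $Q_i$.

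\begin{lemma}\label{types}
For large $n$, the paths in $\mathcal E_n$ have at most $e^{(2\xi\tau+C\varepsilon)n}$ types.
\end{lemma}

\begin{proof}
The number of lists of at most $n/N+1$ non-negative integers with sum at most $(M+5)n$ is at most $e^{\varepsilon n}$, since $N$ is large. This bounds the choices of the gaps $k_{i+1}-k_i$, of the $a_i$, and of the integers
\[
l_i=\lceil d_T(h_{k_i}x_0,h_{k_{i+1}}x_0)\rceil .
\]
Indeed, by (iv), $\sum l_i\le(\tau+\varepsilon)n+(2R_0+1)p\le(\tau+2\varepsilon)n$. There are boundedly many choices of $h_0$. By \eqref{count}, there are then at most $C^pe^{2\xi(\tau+2\varepsilon)n}$ choices of the other $h_{k_i}$.

It remains to count the cubes, with the other data fixed. Choose one path with these data as a reference. Let $\varphi'$ be the endpoint of any other such path. Both paths have the same chart $\Phi_n$, and $|\Phi_n(\varphi')|\le R_1$. By \eqref{top} and (K1), $\Phi^i(\varphi')$ lies in the set $Y_{k_i,n}$ of the reference path, for $0<i<p$.

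Since $k_i$ is confined, there are at most $Ce^{2d(a_i-a_*)}$ choices of $Q_i$. The points $w_0$ and $w_p$ are bounded. So the same estimate holds for $Q_0$ up to a factor independent of $n$, and $Q_p$ has boundedly many choices. By \eqref{sums}, the cubes contribute a factor of at most $e^{C\varepsilon n}$.
\end{proof}

\subsection{Covering one type}
Put $\varrho=\exp\bigl(\xi C_*-(\xi+\Lambda-\varepsilon)\tau n\bigr)$.

\begin{lemma}\label{onetype}
For large $n$, the endpoints of the paths in $\mathcal E_n$ of a given type are covered by at most $e^{C\varepsilon n}\varrho^{-(2\xi-2+\varepsilon)}$ balls of radius $\varrho$.
\end{lemma}

\begin{proof}
Let $Z'$ be the set of these endpoints. Take the $w_i$ and $P_i$ of one path of the given type. Every $\varphi'\in Z'$ satisfies $|\Phi^i(\varphi')-w_i|\le\delta_i$ for all $i$.

For a map $\sigma\colon[0,1]^{2\xi}\to\C^\xi$, write $\sigma_i=(\Phi^i\circ\sigma-w_i)/\delta_i$. We claim that, for each $i$, the set $Z'$ is covered by the images of at most
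\[
C_r^{\,i+1}\exp\bigl(2\xi(a_0+\dots+a_i)/r\bigr)
\]
maps $\sigma$, such that $\sigma_i$ is tame and the derivatives of $\sigma$ of orders $1,\dots,r$ are at most $C_r^{\,i+1}$. Here $C_r$ may depend on $U$, but not on $N$ or $n$.

For $i=0$, cover $\overline B$ by finitely many affine cubes $\sigma$. Apply Lemma~\ref{Y1} to each $\sigma_0$, whose $r$-th derivative is at most $C_re^{a_0}$.

Suppose that the claim holds for $i$, and discard the maps whose images miss $Z'$. Each remaining $\sigma_i$ takes values in the ball of radius $1+\sqrt{2\xi}$. By \eqref{block}, the map
\[
G(u)=\bigl(P_i(w_i+\delta_iu)-w_{i+1}\bigr)/\delta_{i+1}
\]
is holomorphic and bounded by $Ce^{a_{i+1}}$ on the ball of radius $2+\sqrt{2\xi}$. By Cauchy's estimates, $\sigma_{i+1}=G\circ\sigma_i$ has $r$-th derivative at most $C_re^{a_{i+1}}$. Apply Lemma~\ref{Y1} to $\sigma_{i+1}$, and replace $\sigma$ by the maps $\sigma\circ\psi$. Composition with a tame map multiplies the bound on the derivatives of $\sigma$ by at most $C_r$. This proves the claim.

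Take $i=p$, and subdivide the cubes so that $\sigma$ also becomes tame. By \eqref{sums} and the choices of $r$ and $N$, we obtain at most $e^{C\varepsilon n}$ maps $\sigma$ that cover $Z'$, with both $\sigma$ and $\Phi_n\circ\sigma$ tame.

Let $\varphi'=\sigma(u)\in Z'$, and put $L=(d\Phi_n)_{\varphi'}$. Condition (i) for the path ending at $\varphi'$, together with the choice of $C_*$, gives $|\bigwedge^\xi L|\ge1/\varrho$. So $L$ is injective. The complex singular values $s_1\ge\dots\ge s_\xi$ of its inverse have product at most $\varrho$.

We have $\|D\sigma(u)\|\le1$ and $\|L\circ D\sigma(u)\|\le1$. Hence the $(2j-1)$-th and $2j$-th singular values of $D\sigma(u)$ are at most $\min\{1,s_j\}$. Let $t_j$ be the least number of the form $e^{-k}$, $k\in\mathbb Z$, that is at least $\max\{\varrho,\min\{1,s_j\}\}$. Then
\[
t_1\cdots t_\xi\le e^\xi\varrho .
\]
Indeed, if some $s_j<\varrho$, that factor alone gives the bound. Otherwise the product is at most $e^\xi s_1\cdots s_\xi$.

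There are at most $(Cn)^\xi$ possible lists $(t_j)$. For each list and each $\sigma$, Lemma~\ref{Y2} covers the corresponding points of $Z'$ by at most $C_r\varrho^{\,2-2\xi-2\xi/r}$ balls of radius $\varrho$. Since $2\xi/r\le\varepsilon$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cover}]
Let $Z_n$ be the union, over all types, of the balls given by Lemma~\ref{onetype}. Let $Z$ be the set of points that lie in infinitely many $Z_n$. Since $\Pb(\varphi\in Z_n)\ge c/2$ for large multiples $n$ of $N$, we have $\Pb(\varphi\in Z)\ge c/2$. By Lemmas~\ref{types} and~\ref{onetype},
\[
\dim_HZ\le2\xi-2+\varepsilon+\frac{2\xi\tau+C\varepsilon}{(\xi+\Lambda-\varepsilon)\tau}.
\]
The right side tends to $\mathbf d$ as $\varepsilon\to0$, and it does not depend on $U$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Fix $s>\mathbf d$, and take $c$ from Proposition~\ref{cover}. The Borel sets of dimension at most $s$ are closed under countable unions. So one of them, say $Z_*$, has maximal $\mu$-measure. Suppose that $\mu(Z_*)<1$.

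For a unit area differential $q$ with base point $z$, consider its Teichm\"uller disk and put
\[
H(q)=\omega_z\{\zeta:\beta^*(\zeta)\notin Z_*\}.
\]
This function is rotation invariant, and it is harmonic on each disk. By Fatou's theorem and Fubini's theorem, $H(\gf_tq)\to1$ for almost every $q$ whose ray ends outside $Z_*$. These $q$ form a set of positive measure. Since $\gf_t$ preserves $\tilde\nu$, the set $\{H>1-c/4\}$ has positive measure, and so it contains a window $U$.

For this window, $\Pb(\varphi\in Z_*)\le c/4$. Let $Z$ be the set given by Proposition~\ref{cover}. By maximality, $\mu(Z\setminus Z_*)=0$, and hence $\Pb(\varphi\in Z\setminus Z_*)=0$. We obtain $\Pb(\varphi\in Z)\le c/4$, a contradiction.

Thus $\mu$ is carried by a set of dimension at most $s$, for every $s>\mathbf d$. Intersecting these sets along a sequence $s\to\mathbf d$ proves the theorem.\qed

\section{Questions}

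\subsection{}
Lemma~\ref{onetype} uses only the product of the singular values. It therefore allows the extreme case in which all the contraction takes place in one complex direction. The count of \S\ref{sec:one} suggests that the dimension is at most $2\xi-1$ as soon as no direction contracts at a rate above $2\Lambda$. We have not proved such a bound on the rates.

\begin{question}
Is $\dim\mu\le6g-7$ for every $g\ge2$? Does the codimension of $\mu$ tend to infinity with $g$?
\end{question}

\subsection{}
Theorem~\ref{jac} is a statement about averages, and Theorem~\ref{main} gives only an upper bound.

\begin{question}
Does $t^{-1}\log\Jac_{\gf_tq}\beta$ converge to $-(\xi+\Lambda)$ for almost every $q$? Is $\mu$ exact dimensional, with dimension independent of $x_0$?
\end{question}

\end{document}
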